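\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmmain}{Theorem \ref{thm.main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\al}{\alpha}
\newcommand{\sse}{\subseteq}
\newcommand{\re}{{\restriction}}
\newcommand{\ra}{\rightarrow}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Erdos}{Erd{\H{o}}s}
\newcommand{\Nesetril}{Ne{\v{s}}et{\v{r}}il}
\newcommand{\Rodl}{R{\"{o}}dl}
\newcommand{\Komjath}{Komj{\'{a}}th}

\title[The Ramsey theory of saturated Henson graphs]{The Ramsey theory of saturated Henson graphs:\\ the Folkman--\Nesetril--\Rodl\ Theorem\\ for infinitely many colors}
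\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Folkman and of \Nesetril\ and \Rodl, whenever the edges of the $K_k$-free Henson graph are colored with finitely many colors, every finite $K_k$-free graph has a monochromatic induced copy.
Shelah and \Komjath\ showed by forcing that the analogue for infinitely many colors, with a larger $K_k$-free host, is consistent.
We prove it in ZFC:
for every finite graph $B$ and every cardinal $\mu$ there is a graph $G$, with the same clique number as $B$, such that every coloring of the edges of $G$ with $\mu$ colors has a monochromatic induced copy of $B$.
This adds the optimal clique restriction to Hajnal's induced Ramsey theorem.
The case where $B$ is complete settles the edge decomposition problem of \Erdos\ and Hajnal for all finite cliques and all numbers of parts.

The main tool is a reflection theorem, proved by means of complete ideals on successor cardinals, which takes the place of forcing.
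\end{abstract}

\maketitle

\section{Overview}

For $k\ge 3$, the Henson graph $\cH_k$ is the countable homogeneous graph that is universal for countable $K_k$-free graphs \cite{Henson}.
The basic Ramsey theorem for this class says that if the edges of $\cH_k$ receive finitely many colors, then each finite $K_k$-free graph has a monochromatic induced copy.
Two things in this statement are finite: the graph one looks for, and the number of colors.
Dobrinen \cite{Dob3,DobH} showed what survives when the first restriction is removed, by proving that $\cH_k$ has finite big Ramsey degrees.

This paper removes the second restriction.
The host must then be uncountable.
For complete graphs the appropriate statement is the \Erdos--Rado Theorem, and one asks for its analogue when cliques are forbidden.

\begin{question}\label{q.main}
Let $B$ be a finite $K_k$-free graph and let $\mu$ be an infinite cardinal.
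Is there a $K_k$-free graph $G$ such that every coloring of the edges of $G$ with $\mu$ colors has a monochromatic induced copy of $B$?
\end{question}

For complete $B$ the question goes back to \Erdos\ and Hajnal \cite{EH67}.
Hajnal \cite{Hajnal} found a host $G$ for every $B$, but with no control over its cliques.
Shelah \cite{Shelah} and \Komjath\ and Shelah \cite{KS} obtained hosts without large cliques in forcing extensions.
We prove that the answer is positive for all $k$, $B$ and $\mu$.
The proof uses no forcing, no large cardinals and no hypothesis on cardinal arithmetic.

\section{Introduction}

All graphs in this paper have linearly ordered vertex sets.
A \emph{copy} of $B$ in $G$ is an induced subgraph of $G$ which is isomorphic to $B$ as an ordered graph.
We write
\begin{equation}
G\ra (B)^{K_2}_{\mu}
\end{equation}
if every coloring of the edges of $G$ with $\mu$ colors is constant on the edges of some copy of $B$.

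For finite $B$ and finite $\mu$, induced Ramsey graphs were constructed independently by Deuber \cite{Deuber}, by \Erdos, Hajnal and P\'osa \cite{EHP}, and by \Rodl\ \cite{Rodl}.
Folkman \cite{Folkman} showed that, for complete $B$ and two colors, the host need not contain a larger clique.
\Nesetril\ and \Rodl\ proved the general statement.

\begin{thm}[\Nesetril--\Rodl, \cite{NR76,NR77}]\label{thm.FNR}
For every finite $K_k$-free graph $B$ and every finite $\mu$, there is a finite $K_k$-free graph $G$ with $G\ra(B)^{K_2}_{\mu}$.
\end{thm}

\subsection{Infinitely many colors: a brief history and the main obstacle}

\Erdos\ and Hajnal \cite{EH67} studied decompositions of graphs without large cliques into graphs omitting smaller cliques.
The best known instance of their problem asks for a $K_4$-free graph that is not a union of countably many triangle-free graphs; see \cite{Chung}.
Shelah \cite{Shelah} proved that such a graph consistently exists.

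The induced problem developed in parallel.
Hajnal and \Komjath\ \cite{HK} showed that, consistently, some graph of size $\aleph_1$ has no induced Ramsey graph at all.
Thus a theorem of ZFC must restrict $B$.
Shelah \cite{Shelah} proved the consistency of the opposite situation, in which every graph has an induced Ramsey graph for every number of colors.
\Komjath\ and Shelah \cite{KS} strengthened this so that the host omits the complete graphs which the target omits.
In ZFC, Hajnal \cite{Hajnal} proved that every finite graph has an induced Ramsey graph for every number of colors.
Reiher's survey \cite{Reiher} discusses these questions.

The usual proofs of Theorem \ref{thm.FNR}, such as the partite construction \cite{NR81}, pass through finitely many nested subgraphs, each making the coloring a little simpler.
With infinitely many colors, infinitely many such steps are needed, and the intersection of the subgraphs may be empty.
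A sufficiently closed forcing supplies the missing lower bounds, but it also adds the host.
This differs from Harrington's proof of the Halpern--L\"auchli Theorem and its extension to Henson graphs in \cite{DobH}.
There, forcing serves only to locate finite configurations in a ground model tree, and so the outcome is a theorem of ZFC.

\subsection{Main theorem and prior results}

\begin{thmmain}
Let $k\ge3$, let $B$ be a finite $K_k$-free graph, and let $\mu$ be any cardinal.
Then there is a $K_k$-free graph $G$ with $G\ra(B)^{K_2}_{\mu}$.
\end{thmmain}

This contains Hajnal's theorem and, by compactness, Theorem \ref{thm.FNR}.
It shows that the conclusion of \Komjath\ and Shelah holds outright for finite graphs.
Taking $B$ complete gives, for all $n\ge 3$ and all $\mu$, a $K_{n+1}$-free graph which is not a union of $\mu$ many $K_n$-free graphs.
It also follows that every sufficiently saturated model of the theory of $\cH_k$ is a host for all finite $K_k$-free graphs at once (Corollary \ref{cor.main}).
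The theorems on big Ramsey degrees in \cite{DobH}, and their extensions in \cite{Zucker,Balko}, concern countable hosts and finitely many colors.
They motivate the problem but are not used in the proof.

\subsection{Outline of paper}

Section \ref{sec.back} fixes notation and constructs the host graphs.
The proof then has three phases.

Phase I, in Section \ref{sec.labels}, transfers the problem to a graph $\Gamma$ in which cliques are not restricted.
A vertex of $G$ is described by a \emph{label} $(r,Y)$, where $r\in\Gamma$ and $Y$ is a $K_{k-1}$-free set of neighbors of $r$.
We arrange that the color of an edge depends on the set $Y$ of only one of its endpoints.
The sets $Y$ can then be chosen separately for the different vertices of $B$.

Phase II occupies Sections \ref{sec.ideals} and \ref{sec.refl}.
We find a vertex $u$ of $\Gamma$ and a large family of its neighbors, named by finite tuples of ordinals.
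Each member of the family behaves like $u$ on prescribed parts of the family, and has no smaller neighbors in the other parts.
This is the Reflection Theorem \ref{thm.refl}.

In Phase III, Section \ref{sec.main}, we choose a $K_{k-1}$-free subset $Y$ of this family.
The single label $(u,Y)$ determines a color, and reflection passes this color on to every vertex of $B$.

The only result quoted without proof is the \Erdos--Rado Theorem.
Several classical ideas are adapted.
Theorem \ref{thm.labels} and Lemma \ref{lem.stab} are forms of the end-homogeneity and ramification arguments of \cite{ER,EHR}.
Lemma \ref{lem.canon} follows the canonization method of \Erdos, Hajnal and Rado \cite{EHR}.
Lemma \ref{lem.ulam} uses Ulam's matrix \cite{Ulam}, and the set $Y$ is built from the shift graphs of \Erdos\ and Hajnal \cite{EH68}.

\section{Background and the \Erdos--Rado Theorem}\label{sec.back}

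For a vertex $y$ of an ordered graph, $N(y)$ denotes the set of neighbors of $y$ that are \emph{smaller} than $y$.
A set of vertices is $K_q$-free if it contains no clique of size $q$.
For an infinite cardinal $\nu$, let $\beth_0(\nu)=\nu$ and $\beth_{\al+1}(\nu)=2^{\beth_\al(\nu)}$, with suprema at limits.

\begin{thm}[\Erdos--Rado, \cite{ER}]\label{thm.ER}
Let $\nu$ be infinite and $1\le n<\omega$.
Every coloring of the $n$-element subsets of $\beth_n(\nu)^+$ with $\nu$ colors has a homogeneous set of order type $\nu^+$.
\end{thm}

Let $\rho$ be an infinite cardinal, and let $k$ be either an integer $\ge3$ or $\infty$.
We define a graph $U_k(\rho)$ on the regular cardinal $(2^\rho)^+$.
Call a set of vertices \emph{admissible} if it has size at most $\rho$ and, in case $k$ is finite, is $K_{k-1}$-free.
Fix a list $\langle A_y:y<(2^\rho)^+\rangle$ in which each subset of $(2^\rho)^+$ of size at most $\rho$ occurs unboundedly often.
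By recursion, put $N(y)=A_y$ if $A_y\sse y$ and $A_y$ is admissible, and put $N(y)=\emptyset$ otherwise.

If $k$ is finite, then $U_k(\rho)$ is $K_k$-free.
Every admissible set is equal to $N(y)$ for unboundedly many $y$.

\begin{conv}\label{conv.twins}
Suppose that each vertex $y$ of $U_k(\rho)$ carries a function $f_y:N(y)^d\ra\rho$, where $d\ge 1$ is a fixed integer.
For admissible $A$ there are at most $2^\rho$ functions from $A^d$ to $\rho$.
We may therefore fix a function $f_A$ and an unbounded set $\Tw(A)$ of vertices such that
\[
N(y)=A\quad\text{and}\quad f_y=f_A\qquad\text{for all }y\in\Tw(A).
\]
\end{conv}

\section{Coding $K_k$-free graphs by labels}\label{sec.labels}

Fix a finite $k\ge3$ and an ordered graph $\Gamma$, which may contain cliques of any size.

\begin{defn}
A \emph{label} is a pair $(r,Y)$, where $r\in\Gamma$ and $Y$ is a $K_{k-1}$-free subset of $N(r)$.
\end{defn}

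\begin{thm}\label{thm.labels}
For each infinite $\mu$ there is a $K_k$-free graph $G$ with the following property.
Given a coloring $c$ of the edges of $G$ with $\mu$ colors, one can assign a color $e(r,Y,s)$ to each label $(r,Y)$ and each $s\in Y$ in such a way that the following holds.
For every finite sequence of labels $(r_1,Y_1),\dots,(r_n,Y_n)$, there are vertices $x_1<\dots<x_n$ of $G$ such that for $i<m$,
\begin{enumerate}
\item $x_i$ and $x_m$ are adjacent if and only if $r_m\in Y_i$;
\item if they are adjacent, then $c(x_i,x_m)=e(r_i,Y_i,r_m)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\nu\ge\mu+|\Gamma|$ bound the number of labels.
Put $\theta=(2^\nu)^+$, $\rho=\beth_\theta(\nu)$ and $G=U_k(\rho)$.
Given $c$, apply Convention \ref{conv.twins} to the functions $f_y(x)=c(x,y)$.

We build sets $H_\xi\sse G$ for $\xi<\theta$, and give each $x\in H_\xi$ a label $(r(x),Y(x))$.
Write $H_{<\xi}=\bigcup_{\eta<\xi}H_\eta$, and for $s\in\Gamma$ let
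\[
H_{<\xi}(s)=\{x\in H_{<\xi}:s\in Y(x)\}.
\]
At stage $\xi$, consider the pairs $(s,g)$, with $s\in\Gamma$ and $g:H_{<\xi}(s)\ra\mu$, for which some admissible $A$ satisfies
\begin{equation}\label{eq.lit}
A\cap H_{<\xi}=H_{<\xi}(s)\quad\text{and}\quad g\sse f_A.
\end{equation}
For each such pair choose one such set $A(\xi,s,g)$.
For each label of the form $(s,Y)$, put into $H_\xi$ a vertex $x(\xi,s,Y,g)\in\Tw(A(\xi,s,g))$ and give it that label.
Take these vertices to be distinct, above $H_{<\xi}$, and above all sets $A(\eta,s',g')$ with $\eta\le\xi$.
This is possible because, by induction, $|H_{<\xi}|\le\beth_\xi(\nu)\le\rho$.

Each $H_\xi$ is independent.
For $\eta<\xi$, vertices $x\in H_\eta$ and $x'\in H_\xi$ are adjacent exactly when $r(x')\in Y(x)$.

We claim that $H_{<\theta}(s)$ is admissible for every $s\in\Gamma$.
Suppose that $x_1<\dots<x_{k-1}$ is a clique in it.
For each $i$, the vertices $r(x_{i+1}),\dots,r(x_{k-1}),s$ belong to $Y(x_i)\sse N(r(x_i))$.
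Hence $r(x_2),\dots,r(x_{k-1}),s$ form a clique of size $k-1$ in $Y(x_1)$, contrary to the definition of a label.

Let $g_s$ be the function $f_A$ for $A=H_{<\theta}(s)$.
This $A$ satisfies \eqref{eq.lit} with $g=g_s\re H_{<\xi}(s)$.
Thus the vertex
\[
x(\xi,r,Y)=x\bigl(\xi,r,Y,\,g_r\re H_{<\xi}(r)\bigr)
\]
is defined for all $\xi<\theta$ and all labels $(r,Y)$.
For $s\in Y$, put $e_\xi(r,Y,s)=g_s(x(\xi,r,Y))$.
There are at most $2^\nu$ possible functions $e_\xi$, so there are $\xi_1<\xi_2<\cdots$ for which they all equal one function $e$.

Given the labels $(r_i,Y_i)$, let $x_i=x(\xi_i,r_i,Y_i)$.
Then (1) holds.
If $i<m$ and $r_m\in Y_i$, then $c(x_i,x_m)=g_{r_m}(x_i)=e(r_i,Y_i,r_m)$.
\end{proof}

\section{Ideals and boxes}\label{sec.ideals}

In this section $\nu$ and $\lambda$ are infinite cardinals with $\lambda^\nu=\lambda$, and $\kappa=\lambda^+$.
Let $T$ be a nonempty set of size at most $\nu$.
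A \emph{box} in $\kappa^T$ is a product $M=\prod_{\tau\in T}M(\tau)$ of nonempty subsets of $\kappa$, called its \emph{sides}.

An ideal on $\kappa^T$ is \emph{free} if it is proper, is closed under unions of $\lambda$ sets, and contains $\{\xi:\xi(\tau)=z\}$ for all $\tau\in T$ and $z<\kappa$.
Sets in the ideal are \emph{null}, and the other sets are \emph{positive}.
The ideal \emph{concentrates} on $M$ if the complement of $M$ is null.

\begin{lem}[Splitting]\label{lem.ulam}
Let $M$ be a positive box for a free ideal.
\begin{enumerate}
\item If each side of $M$ is colored with at most $\lambda$ colors, then some positive box contained in $M$ has monochromatic sides.
\item There are positive boxes $M^\zeta\sse M$, for $\zeta<\kappa$, such that $M^\zeta(\tau)\cap M^{\zeta'}(\tau)=\emptyset$ whenever $\zeta\ne\zeta'$ and $\tau\in T$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $M$ is a union of at most $\lambda^{|T|}=\lambda$ boxes with monochromatic sides.

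For (2), fix injections $h_z:z\ra\lambda$ for $z<\kappa$, and let $W(\zeta,i)=\{z>\zeta:h_z(\zeta)=i\}$.
For fixed $i$, the sets $W(\zeta,i)$ are pairwise disjoint.
For fixed $\zeta$, the $\lambda$ sets
\[
M\cap\prod_{\tau\in T}W(\zeta,i(\tau)),\qquad i:T\ra\lambda,
\]
cover $M$ up to a null set.
So one of them, given by some function $i_\zeta$, is positive.
The function $i_\zeta$ is the same for $\kappa$ many $\zeta$, and the corresponding boxes are as required.
\end{proof}

If $M$ is a box in $\kappa^{T\times\Theta}$ and $t<\Theta$, then the \emph{section} of $M$ at $t$ is the box $\prod_{\tau\in T}M(\tau,t)$ in $\kappa^T$.

\begin{lem}[Merging]\label{lem.merge}
Let $0<\Theta\le\nu$.
For each $t<\Theta$, let $I_t$ be a free ideal on $\kappa^T$ and let $R_t$ be an $I_t$-positive box.
There is a free ideal on $\kappa^{T\times\Theta}$ which concentrates on the box with sections $R_t$, and such that the section at $t$ of every positive box is $I_t$-positive.
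\end{lem}

\begin{proof}
Identify $\kappa^{T\times\Theta}$ with $(\kappa^T)^\Theta$.
Declare a set null if it is disjoint from some product $\prod_{t<\Theta}(R_t\setminus E_t)$ with $E_t\in I_t$.
These products are nonempty, and the intersection of $\lambda$ of them is another one.
If $E\in I_t$, then the set of points whose $t$-th component lies in $E$ is null.
All the assertions follow.
\end{proof}

The next lemma is our substitute for closed forcing.
It gives a box on which no new behavior can be obtained by passing to a positive subbox.

\begin{lem}[Stabilization]\label{lem.stab}
Let $I$ be a free ideal concentrating on a box $M_*$, and let $|\Omega|\le\nu$.
Suppose that each box $M\sse M_*$ is assigned a set $P(M)\sse\Omega$, and that $M'\sse M$ implies $P(M')\supseteq P(M)$.
Then there are a box $M\sse M_*$ and a free ideal $J\supseteq I$ concentrating on $M$, such that $P(M')=P(M)$ for every $J$-positive box $M'\sse M$.
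\end{lem}

\begin{proof}
For a box $M\sse M_*$, let $J_M$ be the ideal generated, under unions of $\lambda$ sets, by $I$, the complement of $M$, and the boxes $M'\sse M$ with $P(M')\ne P(M)$.
It suffices to find $M$ for which $J_M$ is proper.

Suppose there is none.
Then for each box $M\sse M_*$ there are a set $E(M)\in I$ and a family $\mathcal N(M)$ of at most $\lambda$ boxes $M'\sse M$, each with $P(M')\supsetneq P(M)$, which together cover $M$.
Define families of boxes $\mathcal T_\gamma$, for $\gamma<\nu^+$, as follows.
Let $\mathcal T_0=\{M_*\}$ and $\mathcal T_{\gamma+1}=\bigcup\{\mathcal N(M):M\in\mathcal T_\gamma\}$.
For limit $\gamma$, let $\mathcal T_\gamma$ consist of all nonempty intersections $\bigcap_{\beta<\gamma}M_\beta$ with $M_\beta\in\mathcal T_\beta$.

Since $\lambda^\nu=\lambda$, each $\mathcal T_\gamma$ has size at most $\lambda$, and $\nu^+\le\lambda$.
Hence some $\xi\in M_*$ lies outside $E(M)$ for all $M\in\bigcup_\gamma\mathcal T_\gamma$.
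Choose recursively boxes $M_\gamma\in\mathcal T_\gamma$ containing $\xi$, with $M_{\gamma+1}\in\mathcal N(M_\gamma)$ and with intersections at limits.
The sets $P(M_\gamma)$ form a strictly increasing sequence of length $\nu^+$ of subsets of $\Omega$, which is impossible.
\end{proof}

\section{The Reflection Theorem}\label{sec.refl}

\subsection{Addresses and the statement}

Fix an integer $d\ge1$.

\begin{defn}
An \emph{address} $a$ over a linearly ordered set consists of the following elements of that set, called its \emph{entries}:
\begin{itemize}
\item \emph{columns} $\al_{-d}(a)<\dots<\al_0(a)<\dots<\al_{d-1}(a)$;
\item \emph{in-tags} $\iota_p(a)$ and \emph{out-tags} $o_p(a)$, for $1\le p\le d$;
\item \emph{spare tags} $s_{p,q}(a)$, for $1\le p<q\le d$.
\end{itemize}
We write $a\lhd_p b$ if $o_p(a)=\iota_p(b)$ and $\al_j(a)=\al_{j-p}(b)$ for $0\le j<d$.
In that case $p$ is determined by $a$ and $b$, and $a^b$ denotes the address obtained from $a$ by replacing $o_q(a)$ with $s_{p,q}(b)$ for every $q>p$.
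\end{defn}

\begin{thm}[Reflection Theorem]\label{thm.refl}
For every infinite cardinal $\Theta$ there is an ordered graph $\Gamma$ with the following property.
Suppose that an ordinal $\Phi(y;w_1,\dots,w_d)<\Theta$ is given for each $y\in\Gamma$ and all $w_1,\dots,w_d\in N(y)$.
Then there are a vertex $u\in\Gamma$ and a map $v$ from the addresses over $\Theta$ into $N(u)$ such that:
\begin{enumerate}
\item If $v(a)\in N(v(b))$, then for some $p$ we have $\al_0(a)=\al_{-p}(b)$ and $o_p(a)=\iota_p(b)$.
\item If $a_p\lhd_p b$ for $p=1,\dots,d$, then each $v(a_p)$ lies in $N(v(b))$, and
\[
\Phi\bigl(v(b);v(a_1),\dots,v(a_d)\bigr)=\Phi\bigl(u;v(a_1^b),\dots,v(a_d^b)\bigr).
\]
\end{enumerate}
\end{thm}

We first explain the plan.
The vertex $u$ is chosen last, so we prepare in advance a vertex for each way in which $u$ might behave.
A prepared vertex may have unwanted neighbors, which (1) requires us to discard.
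To make room for this, every vertex comes with many clones, and $u$ is joined to only a small share of them.
A prepared vertex must then imitate $u$ without knowing which clones $u$ will see.
Lemma \ref{lem.stab} allows it to do so on all the relevant clones at once.

\subsection{The construction}

Let $\nu=\beth_\Theta(\Theta)$.
For $\al<\Theta$ define recursively
\[
\nu_\al=2^{\nu+\sum_{\beta<\al}\kappa_\beta},\qquad
\lambda_\al=2^{\nu_\al},\qquad
\kappa_\al=\lambda_\al^+ .
\]
Section \ref{sec.ideals} applies to $\nu_\al,\lambda_\al,\kappa_\al$.
Let $\rho=\sum_{\al<\Theta}\kappa_\al$ and $\Gamma=U_\infty(\rho)$.
Given $\Phi$, Convention \ref{conv.twins} provides a function $\Phi_A:A^d\ra\Theta$ and a set $\Tw(A)$ for every $A\sse\Gamma$ of size at most $\rho$.
Partition each $\kappa_\al$ into sets $Z_{\al,t}$, for $t<\Theta$, of size $\kappa_\al$.

A \emph{path} is a sequence $\pi=(\pi_1>\dots>\pi_p)$ of ordinals below $\Theta$, where $1\le p\le d$.
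A \emph{node} is a pair $\sigma=(\pi,t)$, where $\pi$ is a path and $t<\Theta$.
Its \emph{length} is $p$ and its \emph{column} is $\pi_p$.
Order the paths lexicographically, with each path preceding its proper extensions.
Order the nodes first by $\pi$ and then by $t$.
This is a well-order, since lengths are bounded.
If $p>1$, let $\pi^-=(\pi_2,\dots,\pi_p)$.
The nodes $(\pi^-,t')$, for $t'<\Theta$, are the \emph{parents} of $\sigma$.
They precede $\sigma$ and have the same column.

We treat the nodes in order, and produce the following objects.
\begin{itemize}
\item \emph{Templates} $x$, each with an admissible set $A_x$.
These are introduced at nodes of length $d$.
We let $C_\al$ be the set of templates introduced at nodes $(\pi,t)$ with $\pi_1<\al$.
\item Distinct vertices $v_\al(x,z)\in\Tw(A_x)$, for $x\in C_\al$ and $z<\kappa_\al$.
These form \emph{column} $\al$.
The union of the columns below $\al$ is denoted by $V_{<\al}$.
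\item For each node $\sigma$ of length $p$ and column $\al$, a free ideal $I_\sigma$ on $\kappa_\al^{\Theta^{p-1}}$ concentrating on a box $M_\sigma$.
Here $\Theta^{p-1}$ is the set of sequences of length $p-1$.
\item Boxes $M_\sigma^\zeta\sse M_\sigma$, for $\zeta<\kappa_\al$, called the \emph{options} of $\sigma$, and at most $\nu_\al$ admissible sets, called the \emph{witnesses} of $\sigma$.
\end{itemize}
We will check below that there are at most $\nu$ templates in all.

For a box $M$ belonging to a node of column $\al$, let $[M]$ be the set of all vertices $v_\al(x,z)$ with $x\in C_\al$ and $z$ in some side of $M$.
A set $A\sse\Gamma$ is \emph{thin at} $\sigma$ if it meets $[M_\sigma^\zeta]$ for at most $\Theta$ many $\zeta$.

To \emph{reserve} an option of an already treated node $\sigma$, of column $\al$, means to select an option $M_\sigma^\zeta$ which has not been reserved before and satisfies the following condition:
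\begin{enumerate}
\item[($*$)] $[M_\sigma^\zeta]\cap A=\emptyset$ whenever $A$ is thin at $\sigma$, and $A$ is either a witness of an already treated node of column $\al$ or the set $A_x$ of an already introduced template.
\end{enumerate}
At most $\Theta$ options of each node will be reserved, and ($*$) excludes at most $\nu_\al<\kappa_\al$ options.
So a reservation can always be made.

Now let $\sigma=(\pi,t)$ be the next node, of length $p$ and column $\al$.
At this point $V_{<\al}$ and the sets $C_{\pi_1},\dots,C_{\pi_p}$ are known.

\smallskip\noindent
\textbf{Step 1: the initial box.}
Suppose first that $p=1$.
Choose the vertices $v_\al(x,z)$, for $x\in C_\al$ and $z\in Z_{\al,t}$, above all vertices and all witnesses chosen so far.
These earlier objects involve at most $\rho$ vertices, so this is possible.
Let $M_*$ be the box whose only side is $Z_{\al,t}$.
Let $I$ consist of the sets that meet it in at most $\lambda_\al$ points.

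If $p>1$, reserve an option $R_{t'}$ of each parent $(\pi^-,t')$.
Let $M_*$ be the box with sides $M_*(\tau\cat t')=R_{t'}(\tau)$.
Let $I$ be the ideal obtained from the ideals of the parents by Lemma \ref{lem.merge}.

\smallskip\noindent
\textbf{Step 2: stabilization.}
A \emph{profile} at $\sigma$ is a triple $(\bar t,S,g)$, where $\bar t=(t_1,\dots,t_p)\in\Theta^p$ with $t_p=t$, where $S\sse V_{<\al}$, and where
\[
g:\prod_{q=1}^{p}\bigl(\Theta^{q-1}\times C_{\pi_q}\bigr)\times S^{d-p}\ra\Theta .
\]
There are at most $\nu_\al$ profiles.
Given a profile, put $\sigma_q=(\pi\re q,t_q)$, so that $\sigma_1<\dots<\sigma_p=\sigma$.
An admissible set $A$ \emph{realizes} the profile on boxes $(L_1,\dots,L_p)$, belonging to $\sigma_1,\dots,\sigma_p$ respectively, if the following hold.
\begin{enumerate}
\item[(R1)] $A\cap V_{<\al}=S$, and $[L_q]\sse A$ for all $q\le p$.
\item[(R2)] If $w_q=v_{\pi_q}(x_q,z_q)$ with $z_q\in L_q(\tau_q)$ for $q\le p$, and $w_{p+1},\dots,w_d\in S$, then
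\[
\Phi_A(w_1,\dots,w_d)=g\bigl((\tau_1,x_1),\dots,(\tau_p,x_p),w_{p+1},\dots,w_d\bigr).
\]
\item[(R3)] $A$ is thin at every node preceding $\sigma$, except possibly $\sigma_1,\dots,\sigma_{p-1}$.
\end{enumerate}
For a box $M\sse M_*$, let $P_\sigma(M)$ be the set of profiles which some admissible set realizes on $(M_{\sigma_1},\dots,M_{\sigma_{p-1}},M)$.
Shrinking $M$ can only enlarge $P_\sigma(M)$.
Lemma \ref{lem.stab} gives $M_\sigma\sse M_*$ and $I_\sigma\supseteq I$ such that
\begin{equation}\label{eq.stable}
P_\sigma(M)=P_\sigma(M_\sigma)\quad\text{for every $I_\sigma$-positive box }M\sse M_\sigma .
\end{equation}

\smallskip\noindent
\textbf{Step 3: options, witnesses and templates.}
Obtain the options of $\sigma$ by applying Lemma \ref{lem.ulam}(2) to $M_\sigma$ and $I_\sigma$.
For each profile in $P_\sigma(M_\sigma)$, choose one set realizing it on $(M_{\sigma_1},\dots,M_{\sigma_p})$.
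These sets are the witnesses of $\sigma$.

If $p=d$, then the domain of $g$ does not involve $S$.
In this case, for each pair $(\bar t,g)$ which occurs in some profile in $P_\sigma(M_\sigma)$, introduce the template $x=(\pi,\bar t,g)$.
Let $A_x$ be the witness of one such profile.

\smallskip
This completes the treatment of $\sigma$.
The sets $C_\al$ increase with $\al$, and at most $2^{\Theta+|C_\beta|}$ templates are introduced at nodes with $\pi_1=\beta$.
By induction $|C_\al|\le\beth_\al(\Theta)$, so there are at most $\nu$ templates, as promised.

After all nodes have been treated, reserve one option $R_\sigma$ of each node $\sigma$ of length $d$.
Let
\[
A^*=\bigcup\{[R_\sigma]:\sigma\text{ has length }d\},
\]
and choose $u\in\Tw(A^*)$.

\subsection{Four lemmas}

Let $\pi$ be a path of length $d$ and let $\bar o=(o_1,\dots,o_d)\in\Theta^d$.
The \emph{chain} of $(\pi,\bar o)$ is the increasing sequence of nodes $\sigma_1'<\dots<\sigma_d'$, where $\sigma_q'$ consists of the last $q$ entries of $\pi$ together with $o_q$.
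Each $\sigma_q'$ with $q<d$ is a parent of $\sigma'_{q+1}$.
By Step 1, the side $M_{\sigma'_{q+1}}(\bar o\re q)$ is contained in the side indexed by $\bar o\re(q-1)$ of the option of $\sigma'_q$ which was reserved at $\sigma'_{q+1}$.

\begin{lem}\label{lem.thin}
If $\sigma$ and $\sigma'$ have the same length and column, then $M_\sigma(\tau)$ and $M_{\sigma'}(\tau')$ are disjoint unless $\sigma=\sigma'$ and $\tau=\tau'$.
Moreover, $A^*$ is thin at every node.
\end{lem}

\begin{proof}
For length one, the sets $Z_{\al,t}$ are disjoint.
For greater length, each side lies in a side of a reserved option of a parent.
Different nodes reserve different options, and different options have disjoint sides at each index.
The first assertion follows by induction.

Now let $\sigma$ have length $p$ and column $\al$, and suppose that $v_\al(x,z)\in A^*\cap[M_\sigma^\zeta]$.
Following a chain downward, we see that $z$ lies in a side of a reserved option of some node of length $p$ and column $\al$.
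By the first assertion, this option is $M_\sigma^\zeta$.
Only $\Theta$ options of $\sigma$ are reserved.
\end{proof}

\begin{lem}[Avoidance]\label{lem.avoid}
Let $x=(\pi,\bar t,g)$ be a template, and put $\sigma_p=(\pi\re p,t_p)$.
Let $\sigma'_1,\dots,\sigma'_d$ be the chain of some $(\pi',\bar o)$, in column $\al$, and let $z\in R_{\sigma'_d}(\bar o\re(d-1))$.
If $v_\al(x',z)\in A_x$ for some $x'\in C_\al$, then $\sigma'_p=\sigma_p$ for some $p$.
\end{lem}

\begin{proof}
Suppose not.
Comparing lengths shows that no $\sigma'_q$ is among $\sigma_1,\dots,\sigma_d$.
If $\sigma'_1>\sigma_d$, then $v_\al(x',z)$ was chosen after $A_x$, and it lies above $A_x$.
Otherwise, let $q$ be largest with $\sigma'_q<\sigma_d$.
By (R3), $A_x$ is thin at $\sigma'_q$.
The ordinal $z$ lies in a side of an option of $\sigma'_q$ which was reserved at $\sigma'_{q+1}$, or at the very end if $q=d$.
In both cases $x$ had already been introduced, so ($*$) gives $v_\al(x',z)\notin A_x$.
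\end{proof}

Suppose that boxes $K_\sigma\sse R_\sigma$ are given for the nodes of length $d$.
Call $v_\al(x,z)$ and $v_\al(x,z')$ \emph{equivalent} if $z$ and $z'$ lie in one side of one of the boxes $K_\sigma$ of column $\al$.
By Lemma \ref{lem.thin}, this is an equivalence relation on $\bigcup_\sigma[K_\sigma]$.
It has at most $\nu$ classes.

\begin{lem}[Canonization]\label{lem.canon}
There are $I_\sigma$-positive boxes $K_\sigma\sse R_\sigma$ such that the following holds for each $p\le d$.
\begin{enumerate}
\item[$(\mathrm C_p)$] If $w_1,\dots,w_p\in\bigcup_\sigma[K_\sigma]$ lie in columns $\beta_1>\dots>\beta_p$, and $w_{p+1},\dots,w_d\in A^*\cap V_{<\beta_p}$, then $\Phi_{A^*}(w_1,\dots,w_d)$ is unchanged when $w_1,\dots,w_p$ are replaced by equivalent vertices.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $K_\sigma=R_\sigma$ and shrink the boxes $d$ times.
Each $(\mathrm C_p)$ is preserved under shrinking.
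Assume that $(\mathrm C_{p-1})$ holds; for $p=1$ nothing is assumed.
Let $\sigma$ have column $\beta$.
Color each $z$ in a side of $K_\sigma$ by the function
\[
(E_1,\dots,E_{p-1},x,w_{p+1},\dots,w_d)\ \longmapsto\
\Phi_{A^*}\bigl(w_1,\dots,w_{p-1},v_\beta(x,z),w_{p+1},\dots,w_d\bigr).
\]
Here $E_1,\dots,E_{p-1}$ range over equivalence classes in strictly decreasing columns above $\beta$, each $w_q$ with $q<p$ is any member of $E_q$, $x\in C_\beta$, and $w_{p+1},\dots,w_d\in A^*\cap V_{<\beta}$.
The function is well defined by $(\mathrm C_{p-1})$.
There are at most $\nu_\beta$ such functions.
Applying Lemma \ref{lem.ulam}(1) to all the boxes $K_\sigma$ simultaneously gives $(\mathrm C_p)$.
\end{proof}

Fix such boxes.
For a path $\pi$ of length $d$ and $\bar o\in\Theta^d$, write
\[
K(\pi,\bar o)=K_{(\pi,o_d)}(o_1,\dots,o_{d-1}).
\]
Let $\sigma'_p$ be the $p$-th node in the chain of $(\pi,\bar o)$.
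Repeated use of the last clause of Lemma \ref{lem.merge} shows that
\begin{equation}\label{eq.section}
\prod_{\tau\in\Theta^{p-1}}K\bigl(\pi,\tau\cat(o_p,\dots,o_d)\bigr)
\quad\text{is an $I_{\sigma'_p}$-positive subbox of }M_{\sigma'_p}.
\end{equation}

\begin{lem}[Lifting]\label{lem.lift}
Let $\pi$ be a path of length $d$, let $\bar t\in\Theta^d$, and put $\sigma_p=(\pi\re p,t_p)$.
For each $p$, let $L_p\sse M_{\sigma_p}$ be an $I_{\sigma_p}$-positive box of the form \eqref{eq.section}.
Define $g$ by
\[
g\bigl((\tau_1,x_1),\dots,(\tau_d,x_d)\bigr)
=\Phi_{A^*}\bigl(v_{\pi_1}(x_1,z_1),\dots,v_{\pi_d}(x_d,z_d)\bigr),
\qquad z_p\in L_p(\tau_p).
\]
Then $(\pi,\bar t,g)$ is a template.
\end{lem}

\begin{proof}
Let $S_p=A^*\cap V_{<\pi_p}$.
By $(\mathrm C_p)$, there is a function $g_p$ such that $A^*$ satisfies (R1) and (R2) for the profile $\mathfrak p_p=(\bar t\re p,S_p,g_p)$ on $(L_1,\dots,L_p)$.
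In particular, $g=g_d$ is well defined.

We show by induction on $p$ that $\mathfrak p_p\in P_{\sigma_p}(L_p)$.
By \eqref{eq.stable} it then belongs to $P_{\sigma_p}(M_{\sigma_p})$, and the case $p=d$ is the lemma.
For $p=1$, the set $A^*$ realizes $\mathfrak p_1$ on $L_1$, by Lemma \ref{lem.thin}.

Let $p<d$, and let $A$ be the witness of $\sigma_p$ chosen for $\mathfrak p_p$.
We check that $A$ realizes $\mathfrak p_{p+1}$ on $(M_{\sigma_1},\dots,M_{\sigma_p},L_{p+1})$.
Since $A\cap V_{<\pi_p}=S_p$ and $[L_{p+1}]\sse S_p$, condition (R1) holds.
Condition (R2) holds because $g_p$ and $g_{p+1}$ are both read off from $\Phi_{A^*}$.
For (R3), let $\sigma'<\sigma_{p+1}$ be a node different from $\sigma_1,\dots,\sigma_p$.
There are three cases.

\emph{Case 1: $\sigma'<\sigma_p$.}
Then $A$ is thin at $\sigma'$, as it realizes $\mathfrak p_p$.

\emph{Case 2: $\sigma'=(\pi\re p,t')$ with $t'>t_p$.}
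We show that $A$ is disjoint from $[M_{\sigma'}]$.
If $p=1$, the vertices of $[M_{\sigma'}]$ were chosen above $A$.
If $p>1$, then $\sigma'$ has the same parents as $\sigma_p$.
These parents precede $\sigma_p$, and their paths begin with $\pi_2$, so none of them is among $\sigma_1,\dots,\sigma_{p-1}$.
Hence $A$ is thin at each of them.
When their options were reserved at $\sigma'$, the set $A$ was a witness of an already treated node of the same column.
So ($*$) applies.

\emph{Case 3: the path of $\sigma'$ properly extends $\pi\re p$.}
Then the column of $\sigma'$ is below $\pi_p$.
In that column $A$ agrees with $A^*$, which is thin at $\sigma'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.refl}}

Choose a point $z(\pi,\bar o)$ in each set $K(\pi,\bar o)$.
Let $b$ be an address over $\Theta$, and omit $b$ from the notation for its entries.
Put
\[
\pi=(\al_{-1},\dots,\al_{-d}),\qquad \bar t=(\iota_1,\dots,\iota_d),\qquad \sigma_p=(\pi\re p,\iota_p).
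\]
For $1\le p\le d$, let $L_p$ be the box with sides
\[
L_p(\tau)=K\bigl((\al_{d-1-p},\dots,\al_{-p}),\ \tau\cat(\iota_p,s_{p,p+1},\dots,s_{p,d})\bigr),
\qquad\tau\in\Theta^{p-1}.
\]
The last $p$ entries of the displayed path form $\pi\re p$.
So by \eqref{eq.section}, $L_p$ is a positive subbox of $M_{\sigma_p}$.
Lemma \ref{lem.lift} gives a template $x(b)=(\pi,\bar t,g)$, which belongs to $C_{\al_0}$.
Note that $x(b)$ does not depend on the out-tags of $b$.
Define
\[
z(b)=z\bigl((\al_{d-1},\dots,\al_0),(o_1,\dots,o_d)\bigr),
\qquad v(b)=v_{\al_0}(x(b),z(b)).
\]
Then $v(b)\in A^*=N(u)$ and $v(b)\in\Tw(A_{x(b)})$.

If $v(a)\in N(v(b))=A_{x(b)}$, then Lemma \ref{lem.avoid} gives $p$ such that
\[
\bigl((\al_{p-1}(a),\dots,\al_0(a)),\,o_p(a)\bigr)=\sigma_p .
\]
This proves (1).

Suppose that $a_p\lhd_p b$ for all $p$, and let $\tau_p=(o_1(a_p),\dots,o_{p-1}(a_p))$.
Then
\[
z(a_p)\in M_{\sigma_p}(\tau_p),\qquad z(a_p^b)\in L_p(\tau_p),\qquad x(a_p^b)=x(a_p).
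\]
By (R1) for $A_{x(b)}$, we have $v(a_p)\in N(v(b))$.
By (R2), the left side of the equation in (2) is
\[
g\bigl((\tau_1,x(a_1)),\dots,(\tau_d,x(a_d))\bigr).
\]
By the definition of $g$, so is the right side.
\qed

\section{Every finite graph has a Ramsey graph with the same clique number}\label{sec.main}

\begin{mainthm}\label{thm.main}
Let $k\ge3$, let $B$ be a finite $K_k$-free graph, and let $\mu$ be any cardinal.
Then there is a $K_k$-free graph $G$ with $G\ra(B)^{K_2}_{\mu}$.
\end{mainthm}

We may assume that $\mu$ is infinite.
The proof produces a monochromatic copy of $B$ with its order reversed.
This suffices, since $B$ is arbitrary.

\subsection{Choice of the host}

Let $n=|B|$ and $d=2^n$.
Identify the vertices of $B$, in order, with the integers $d+2^i$ for $1\le i\le n$.
The \emph{length} of an edge $\{w<w'\}$ is $w'-w$.
Lengths are less than $d$, and distinct edges have distinct lengths.
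For $m\in B$, let $N_B(m)$ be the set of smaller neighbors of $m$ in $B$, and put
\[
Q_m=\{m-w:w\in N_B(m)\}.
\]
An edge of $B$ is \emph{inner} if it is contained in some $N_B(m)$.
Let $\cF$ be the family of all sets $F$ of edges of $B$ such that, for each $m\in B$, the edges of $F$ inside $N_B(m)$ form a forest.

Let $h$ be the number of entries in an address, and put
\[
h'=h+2|\cF|,\qquad \theta=\beth_{h'}(\mu)^+,\qquad \Theta=\beth_{hd}(\theta)^+ .
\]
Let $\Gamma$ be given by Theorem \ref{thm.refl} for $d$ and $\Theta$.
Let $G$ be given by Theorem \ref{thm.labels} for $\Gamma$, $k$ and $\mu$.
Fix a coloring of the edges of $G$ with $\mu$ colors, and let $e$ be as in Theorem \ref{thm.labels}.

For $r\in\Gamma$ and $w_1,\dots,w_d\in N(r)$, let $\Phi(r;w_1,\dots,w_d)$ be the set of pairs $(j,Q)$, with $j<\mu$ and $Q\sse\{1,\dots,d\}$, for which there is a label $(r,Y)$ satisfying
\begin{equation}\label{eq.Phi}
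w_p\in Y\quad\text{and}\quad e(r,Y,w_p)=j\qquad\text{for all }p\in Q .
\end{equation}
The function $\Phi$ takes at most $2^\mu\le\theta$ values, so Theorem \ref{thm.refl} provides $u$ and $v$.

Color each subset of $\Theta$ of size $hd$ by recording $\Phi(u;v(a_1),\dots,v(a_d))$ for each of the finitely many ways of forming addresses $a_1,\dots,a_d$ from its elements.
Theorem \ref{thm.ER} gives a homogeneous set of order type $\theta^+$.
Identify $\theta\times\theta$, ordered lexicographically, with a subset of that set.
We obtain the following.
\begin{enumerate}
\item[(I)] For addresses over $\theta\times\theta$, the value $\Phi(u;v(a_1),\dots,v(a_d))$ depends only on the order relations and equalities among the entries of $a_1,\dots,a_d$.
\end{enumerate}
The two coordinates of an element of $\theta\times\theta$ are called its \emph{rank} and its \emph{mark}.

\subsection{Addresses for the vertices of $B$}

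Order $\mathbb Z^3$ lexicographically.
For each integer $w\ge2$, define an address $b_w$ over $\mathbb Z^3$ by
\[
\al_j=(0,w+j,0),\quad
\iota_q=(q,w,0),\quad
s_{p,q}=(q,w+q-p,w),\quad
o_q=(q,w+q,\varepsilon).
\]
Here $\varepsilon=0$ if $\{w,w+q\}$ is an edge of $B$, and $\varepsilon=1$ otherwise.

For $m\in B$ and $1\le p\le d$, let $a_{m,p}$ be obtained from $b_{m-p}$ by setting $o_p=(p,m,0)$.
Then $a_{m,p}\lhd_p b_m$, and $a_{m,p}=b_{m-p}$ if $p\in Q_m$.
Put $c_{m,p}=(a_{m,p})^{b_m}$.
Thus $o_q(c_{m,p})=(q,m-p+q,m)$ for $q>p$.

In each of these addresses, the entries are already distinguished by their first two coordinates.
These coordinates are the same in all the addresses, up to translating the second one.
Hence the $h$ entries are ordered in the same way in all of them.
We call this the \emph{standard order}.

\begin{lem}\label{lem.coincide}
Let $m\in B$, $p>p'$, $w=m-p$ and $w'=m-p'$.
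If $c_{m,p}$ and $c_{m,p'}$ share an entry which is a tag of either of them, then $\{w,w'\}$ is an edge of $B$.
Moreover, the entry is $o_q(c_{m,p})=\iota_q(c_{m,p'})$ for $q=w'-w$.
\end{lem}

\begin{proof}
Tags and columns differ in the first coordinate.
The third coordinate of a spare tag is $w$ in the first address and $w'$ in the second.
All other third coordinates lie in $\{0,1,m\}$, so a spare tag is not shared.

The shared entry is therefore an in-tag or out-tag in both addresses, with the same index $q$.
Its second coordinate lies in $\{w,w+q\}\cap\{w',w'+q\}$, so $w+q=w'$.
Thus it is $o_q(c_{m,p})=\iota_q(c_{m,p'})$, and its third coordinate is $0$.
Since $q<p$, it equals $o_q(b_w)$, and so $\{w,w'\}$ is an edge.
\end{proof}

\subsection{A $K_{k-1}$-free set of neighbors of $u$}

Fix an enumeration of $\cF$, and an injective coding of finite sequences from $\theta$ by elements of $\theta$.
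Let $y$ be a subset of $\theta$ of size $h'$.
Split its last $2|\cF|$ elements into consecutive pairs $y_F^-<y_F^+$, one for each $F\in\cF$, following the enumeration.

Define an address $a(y)$ over $\theta\times\theta$ as follows.
The ranks of its entries are the first $h$ elements of $y$, assigned in the standard order.
Its columns and spare tags have mark $0$.
If $p$ is the length of an inner edge $f$, then the marks of $\iota_p$ and $o_p$ are the codes of
\[
\langle y_F^-:f\in F\in\cF\rangle\quad\text{and}\quad\langle y_F^+:f\in F\in\cF\rangle ,
\]
respectively.
For every other $p$, the mark of $\iota_p$ is $0$ and the mark of $o_p$ is $1$.
Let
\[
Y=\{v(a(y)):y\sse\theta,\ |y|=h'\}\sse N(u).
\]

\begin{lem}\label{lem.sparse}
$Y$ is $K_{k-1}$-free.
\end{lem}

\begin{proof}
Put $q=k-1$, and suppose that $v(a(y_1))<\dots<v(a(y_q))$ is a clique.
By Theorem \ref{thm.refl}(1), for $i<i'$ there is $p$ with $o_p(a(y_i))=\iota_p(a(y_{i'}))$.
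Comparing marks shows that $p$ is the length of an inner edge $f_{ii'}$, and that
\begin{equation}\label{eq.shift}
(y_i)_F^+=(y_{i'})_F^-\qquad\text{whenever }f_{ii'}\in F\in\cF .
\end{equation}
If $k=3$ there are no inner edges, and we are done.
So let $q\ge3$.

We claim that if $l\ge3$ and $i_1<\dots<i_l$, then
\begin{equation}\label{eq.cycle}
\{f_{i_1i_2},\,f_{i_2i_3},\dots,f_{i_{l-1}i_l},\,f_{i_1i_l}\}\notin\cF .
\end{equation}
Indeed, if this set $F$ belonged to $\cF$, then \eqref{eq.shift} would give
\[
(y_{i_1})_F^+=(y_{i_2})_F^-<(y_{i_2})_F^+\le(y_{i_l})_F^-=(y_{i_1})_F^+ .
\]

Taking $l=3$, we see that $f_{ii'},f_{i'i''},f_{ii''}$ are always the three edges of a triangle in $B$.
So $f_{12},\dots,f_{1q}$ are distinct and pairwise intersecting.
Either they have a common vertex, or $q=4$ and they form a triangle.

In the first case, write $f_{1i}=\{w_1,w_i\}$.
Then $f_{ii'}=\{w_i,w_{i'}\}$ for all $i<i'$, so $w_1,\dots,w_q$ is a clique in $B$.
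The set in \eqref{eq.cycle} for $l=q$ is a single cycle through all of these vertices.
Since it is not in $\cF$, the clique is contained in some $N_B(m)$.
Adding $m$ gives a clique of size $k$ in $B$, a contradiction.

In the second case, $f_{23}=f_{14}$ and $f_{34}=f_{12}$.
The set in \eqref{eq.cycle} for $l=4$ then has only two edges.
Hence it belongs to $\cF$, again a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

By Lemma \ref{lem.sparse}, $(u,Y)$ is a label.
By Theorem \ref{thm.ER}, there are a color $j$ and an infinite set $E\sse\theta$ such that
\begin{equation}\label{eq.j}
e\bigl(u,Y,v(a(y))\bigr)=j\qquad\text{for all }y\sse E\text{ of size }h'.
\end{equation}
Let $\Xi\sse\mathbb Z^3$ be the finite set of entries of the addresses $b_m$, $a_{m,p}$ and $c_{m,p}$, for $m\in B$ and $1\le p\le d$.
Choose an increasing map $\rk:\Xi\ra E$.
Above its range, choose successive blocks $J_F\sse E$, for $F\in\cF$, each with $n+1$ elements.
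Define $\varphi:\Xi\ra\theta\times\theta$ by $\varphi(\xi)=(\rk\xi,0)$.
Increasing maps act on addresses entry by entry, and they preserve the relations $\lhd_p$ and the operation $a^b$.
Put
\[
r_m=v(\varphi(b_m))\qquad(m\in B).
\]

Fix $m\in B$.
For each $F\in\cF$, the edges of $F$ inside $N_B(m)$ form a forest.
Hence there is $\eta_F:N_B(m)\ra\{1,\dots,n\}$ such that $\eta_F(w')=\eta_F(w)+1$ for each such edge $\{w<w'\}$.
For $w=m-p\in N_B(m)$, let $y(w)\sse E$ consist of the $h$ values of $\rk$ on the entries of $c_{m,p}$, together with the elements in positions $\eta_F(w)$ and $\eta_F(w)+1$ of each block $J_F$.

Suppose that $\{w<w'\}\sse N_B(m)$ is an edge, of length $q$.
It is inner, and $y(w)_F^+=y(w')_F^-$ for every $F\in\cF$ containing it.
So $o_q(a(y(w)))$ and $\iota_q(a(y(w')))$ have the same mark.
By Lemma \ref{lem.coincide}, these are the only tags shared between the addresses $c_{m,p}$ with $p\in Q_m$, and all columns have mark $0$.
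We can therefore assign marks to the elements of $\Xi$ consistently, obtaining a map $\varphi_m:\Xi\ra\theta\times\theta$ which gives each $\xi$ the rank $\rk\xi$ and satisfies
\[
\varphi_m(c_{m,p})=a(y(m-p))\qquad\text{for all }p\in Q_m .
\]
The map $\varphi_m$ is increasing, because $\rk$ is.

By \eqref{eq.j}, the label $(u,Y)$ shows that $(j,Q_m)$ belongs to the first of the following sets:
\begin{align*}
\Phi\bigl(u;\langle v(\varphi_m(c_{m,p})):1\le p\le d\rangle\bigr)
&=\Phi\bigl(u;\langle v(\varphi(c_{m,p})):1\le p\le d\rangle\bigr)\\
&=\Phi\bigl(r_m;\langle v(\varphi(a_{m,p})):1\le p\le d\rangle\bigr).
\end{align*}
The first equality is (I), and the second is Theorem \ref{thm.refl}(2).
For $p\in Q_m$ we have $v(\varphi(a_{m,p}))=r_{m-p}$.
So by \eqref{eq.Phi} there is a label $(r_m,Y_m)$ such that
\[
r_w\in Y_m\quad\text{and}\quad e(r_m,Y_m,r_w)=j\qquad\text{for all }w\in N_B(m).
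\]

If $w<m$ are nonadjacent vertices of $B$, then $r_w\notin N(r_m)$ by Theorem \ref{thm.refl}(1).
Indeed, $\al_0(b_w)=\al_{-p}(b_m)$ forces $p=m-w$, and for this $p$ we have $o_p(b_w)\ne\iota_p(b_m)$.
In particular, $r_w\notin Y_m$.

Finally, apply Theorem \ref{thm.labels} to the labels $(r_m,Y_m)$, listed in decreasing order of $m$.
The resulting vertices of $G$ induce a copy of $B$ with its order reversed, and all edges of this copy have color $j$.
\qed

\begin{rem}\label{rem.size}
The cardinals used in the proof are all smaller than the least $\chi>\mu$ with $\beth_\chi=\chi$.
Thus $|G|<\chi$.
\end{rem}

\begin{cor}\label{cor.main}
Let $k\ge3$, let $\mu$ be infinite, and let $\chi$ be as in Remark \ref{rem.size}.
\begin{enumerate}
\item There is a $K_{k+1}$-free graph which is not a union of $\mu$ many $K_k$-free graphs.
\item If the edges of a $\chi$-saturated model of the theory of $\cH_k$ are colored with $\mu$ colors, then every finite $K_k$-free graph occurs as a monochromatic induced subgraph.
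\item Theorem \ref{thm.main} also holds for the graph obtained from a finite $K_k$-free graph by replacing each vertex with an independent set of any cardinality $\lambda$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $B=K_k$.
For (2), saturation and the extension property of $\cH_k$ imply that the model contains every $K_k$-free graph of size less than $\chi$ as an induced subgraph.

For (3), let $\delta=(2^{\lambda+\mu})^+$, and take a $K_k$-free $G$ with $G\ra(B)^{K_2}_{2^\delta}$.
Replace each vertex $x$ of $G$ by the independent set $\{x\}\times\delta$.
The resulting graph is $K_k$-free.
A coloring of its edges assigns to each edge $\{x<x'\}$ of $G$ a function $\delta\times\delta\ra\mu$.
On some copy $x_1<\dots<x_n$ of $B$, all edges receive the same function $f$.
By the \Erdos--Rado Theorem for pairs, there are sets $D_1<\dots<D_n$ of order type $\lambda$ such that $f$ is constant on $\bigcup_{i<m}D_i\times D_m$.
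Then $\bigcup_i\{x_i\}\times D_i$ is the required copy.
\end{proof}

\section{Future Directions}

The proof has three parts: coding by labels, reflection in an unrestricted graph, and the choice of one $K_{k-1}$-free set which fixes the color.
The finiteness of $B$ enters through the bound $d$, and we use that only edges are colored.
We have not been able to remove either restriction, apart from the infinite targets in Corollary \ref{cor.main}(3).

\begin{question}
Is it provable in ZFC that for all $k\ge3$ and all infinite $\mu$, some $K_k$-free graph contains a monochromatic induced copy of $\cH_k$ under every coloring of its edges with $\mu$ colors?
\end{question}

A positive answer would combine the infinite target of \cite{DobH} with the infinitely many colors of this paper.
By \cite{HK}, one cannot go on to arbitrary targets of size $\aleph_1$.

\begin{question}
Does Theorem \ref{thm.main} hold in ZFC when the copies of an arbitrary finite ordered $K_k$-free graph are colored, in place of the edges?
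\end{question}

For triangles, the argument of Section \ref{sec.labels} leaves a color which depends on two of the sets $Y$, so these sets can no longer be chosen separately.
Lastly, the bound in Remark \ref{rem.size} is very large.
It would be interesting to know whether a host of size less than $\beth_\omega(\mu)$ always exists, as it does in the \Erdos--Rado Theorem.

\end{document}
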